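\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\title{\bf Non-uniqueness for the generalized Benjamin-Ono equations below the critical space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\FF{\mathbb{F}}
\def\C{\mathcal{C}}
\def\H{\mathcal{H}}
\def\LL{\mathcal{L}}
\def\M{\mathcal{M}}
\def\N{\mathcal{N}}
\def\T{\mathcal{T}}
\def\eps{\varepsilon}
\def\vs{\varsigma}
\def\jx{\langle x\rangle}
\def\on{{\rm on}}
\def\off{{\rm off}}
\def\supp{\mathop{\rm supp}\nolimits}
\def\sgn{\mathop{\rm sgn}\nolimits}
\def\re{\mathop{\rm Re}\nolimits}

\begin{document}
\maketitle

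\noindent{\bf Abstract.}\, Let $k\geq4$ be even. For either sign and every $s<s_k=1/2-1/k$, we construct two distinct solutions of $\partial_tu+\H\partial_x^2u\pm u^k\partial_xu=0$ in $\C([0,T],H^s(\R))$ with the same initial data. Both conserve the mass and are strong limits of smooth solutions. Since Vento proved local well-posedness for $s\geq s_k$, the scaling exponent is the exact threshold for uniqueness among such limits, even for the defocusing equation.

\section{Introduction}

We consider real-valued solutions of the generalized Benjamin-Ono equations
\begin{equation}\label{gBO}\tag{gBO}
\left\{\begin{array}{l}\partial_tu+\H\partial_x^2u\pm u^k\partial_xu=0,\quad x\in\R,\\ u(0,x)=u_0(x),\end{array}\right.
\end{equation}
where $\H$ is the Hilbert transform, with symbol $-i\sgn\xi$. When $k$ is even, the plus sign is defocusing and the minus sign is focusing.

\vskip 0.3cm
The equation is preserved by the change $u\mapsto\lambda^{1/k}u(\lambda^2t,\lambda x)$, and so is the $\dot H^{s_k}$ norm of the data, where $s_k=1/2-1/k$. A basic question is whether $s_k$ separates the Sobolev spaces in which the data determine the solution from those in which they do not.

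\vskip 0.3cm
For $k=1$ the equation is integrable. Ionescu and Kenig \cite{IK} proved well-posedness in $L^2(\R)$, and Killip, Laurens and Vi\c san \cite{KLV} reached every $s>s_1=-1/2$. These results hold although the flow map is not smooth. Lack of smoothness of the flow therefore does not settle the question. For $k=2$, Kenig and Takaoka \cite{KT} obtained well-posedness in $H^{1/2}(\R)$, and for $k=3$ Vento \cite{Ve} obtained it for $s>1/3$.

\vskip 0.3cm
For $k\geq4$ the positive side is known. After the works of Molinet and Ribaud \cite{MR1,MR2} and of Burq and Planchon \cite{BP}, Vento \cite{Ve} proved local well-posedness for arbitrary data in $\dot H^{s_k}(\R)$ and in $H^s(\R)$, $s\geq s_k$. Kim and Kwon \cite{KK} used this theory to prove scattering in the energy space for the defocusing equation with even $k\geq6$. See \cite{CLS} for the local theory with stronger dispersion.

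Below $s_k$, the flow map is not of class $\C^{k+1}$ \cite{MR1}, and solitary waves, when they exist, give further instability results \cite{BL}. For Schr\"odinger equations, norm inflation and loss of regularity below scaling are proved in \cite{CCT,AC}. Results of this kind leave room for a unique solution that depends continuously on the data in a weaker topology. In particular, they do not exclude that all limits of smooth solutions with a given initial value coincide. Passing to such limits is the usual way to build weak solutions, see \cite{GV}.

\vskip 0.3cm
We prove here that these limits need not coincide, for every even $k\geq4$ and every $s<s_k$. Non-uniqueness for periodic dispersive equations has been obtained for generalized solutions by Christ \cite{Ch}, and by Gismondi, Ma, Pathak and Radu \cite{GMPR}, whose convex integration scheme also applies to (\ref{gBO}) on the circle. Our solutions are of a different nature. For $t>0$ they are bounded, locally in $H^2$, and satisfy the equation almost everywhere.

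They are closer to the examples known in fluid mechanics, where a difference emerges from infinitely small scales at $t=0$. This idea appears in the works of Jia and \v Sver\'ak \cite{JS} and Vishik \cite{Vi}. Coiculescu and Palasek \cite{CP} realized it for the Navier-Stokes equations by a cascade through a discrete sequence of scales, see also \cite{HQSZ}. We borrow this general scheme, together with Tao's view of such a cascade as a circuit \cite{Ta}. The interactions that drive our cascade come from weakly nonlinear geometric optics \cite{JMR,CDS}.

\section{Notations and main results}
\subsection{Notations}

We write $A\lesssim B$ when $A\leq CB$, and $A\sim B$ when $A\lesssim B\lesssim A$. The norm of $L^2(\R)$ is $\|\cdot\|$, and $\jx=(1+x^2)^{1/2}$. We set $D=-i\partial_x$, and $P_\pm$ are the projections on positive and negative frequencies. The letters $\vs,\vs'$ denote signs.

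From now on $k\geq4$ is even, $p=k+1$, $\mu=\pm1/p$ and $\omega(\xi)=\xi|\xi|$. Then (\ref{gBO}) reads
$$\LL u+\mu\partial_x(u^p)=0,\qquad \LL=\partial_t+\H\partial_x^2=\partial_t+i\omega(D).$$

We use two standard consequences of the energy method, see \cite{Io}. First, data in $H^\infty$ generate a solution in $H^\infty$, which continues as long as its $H^2$ norm is bounded, and the condition $xu\in L^2$ persists. Second, if $U$ is real, bounded and Lipschitz in $x$, then $\LL w+\partial_x(Uw)=0$ is well-posed in $L^2$, and $\frac d{dt}\|w\|^2=-\int\partial_xU\,w^2$.

\subsection{Main results}

\begin{theorem}\label{th-main}
Let $k\geq4$ be even, fix either sign in (\ref{gBO}), and let $0\leq s<s_k$. There exist $T>0$, a compactly supported $u_0\in H^s(\R)\cap\C^\infty(\R\setminus\{0\})$, and two solutions $u^\on,u^\off\in\C([0,T],H^s(\R))$ of (\ref{gBO}) with initial data $u_0$, such that
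$$u^\on(t)\neq u^\off(t)\quad\mbox{for all }0<t\leq T.$$
Each of these solutions has the following properties.
\begin{enumerate}[(i)]
\item It is the limit in $\C([0,T],H^s(\R))$ of a sequence of solutions belonging to $\C([0,T],H^\infty(\R))$. In particular its $L^2$ norm is constant.
\item For $t>0$, one has $u(t)\in H^2_{\rm loc}(\R)$ and $|u(t,x)|\leq C(|x|+t^{1/2})^{-1/k}$.
\end{enumerate}
Moreover, $\|u_0\|_{H^s}$ can be taken arbitrarily small.
\end{theorem}

By (ii), $u^p\in L^1([0,T],L^2(\R))$, so the equation makes sense in distributions and in Duhamel form. Vento's theorem \cite{Ve} states that for $s\geq s_k$, every $u_0\in H^s(\R)$ has a neighborhood on which the flow is defined up to some time $T>0$ and is Lipschitz into $\C([-T,T],H^s(\R))$. Combining the two results gives the following.

\begin{theorem}\label{th-sharp}
Let $k\geq4$ be even and $s\in\R$. Then (\ref{gBO}) is locally well-posed in $H^s(\R)$ if and only if $s\geq s_k$. If $s<s_k$, there is $u_0\in H^s(\R)$ such that, for every small $t>0$, the map $u(0)\mapsto u(t)$ defined by smooth solutions has no extension that is continuous at $u_0$ from $H^s(\R)$ to $\mathcal D'(\R)$.
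\end{theorem}

\begin{remark}
The bound in (ii) is scale invariant. It puts $\sup_t|u(t,\cdot)|$ in weak $L^k$, whereas the resolution space of \cite{Ve} requires this function to be in $L^k$.
\end{remark}

\begin{remark}
We do not treat odd $k$. The proof uses the phase shift that one wave induces on another, and this effect is absent at leading order when $k$ is odd. The datum $u_0$ depends on $s$.
\end{remark}

The solutions are sums of narrow beams, grouped in stages $j=0,1,2,\dots$ whose frequencies grow geometrically. Stage $j$ acts at a time $\tau_j$, and $\tau_j\to0$. The proof has three ingredients.
\begin{itemize}
\item In each stage, four \emph{pumps} collide and generate a slow fifth beam, the \emph{signal}, by a resonant interaction. All beams diverge, so that they remain under control after they have been used. The resonance is the pseudo-conformal image of a resonance between plane waves, like those studied in \cite{GT}.
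\item Before the collision, one pump crosses the signal of stage $j+1$, in the presence of an intense sixth beam, the \emph{booster}. This changes the phase of the pump. We tune the data so that the generation is coherent if the incoming signal is present, and almost cancels if it is absent. The same data then allow two evolutions, with all signals on or all signals off.
\item To pass to exact solutions we must estimate the linearized equation
\begin{equation}\label{eq-lin}\LL w+\partial_x(Vw)=f,\qquad V=p\mu z^k,\end{equation}
around an approximate solution $z$. The energy estimate gives a growth $(t/t')^C$ with $C$ large. One cannot compensate for it by making $z$ more accurate: avoiding resonances of higher order requires narrower beams, and this increases $C$. We show instead that errors pass from one stage to the next only through the profiles of the beams, for which both evolutions are strongly stable. This reduces the growth to $(t/t')^{1/10}$.
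\end{itemize}

Section \ref{sec-beams} describes the beams and their resonances. The approximate solutions are built in Section \ref{sec-app}, and Section \ref{sec-lin} contains the estimate for (\ref{eq-lin}). Theorems \ref{th-main} and \ref{th-sharp} are proved in Section \ref{sec-proof}.

\section{The network of beams}\label{sec-beams}

Fix $0<\delta<1/2$, small in terms of $k$, such that $s<(1-\delta)s_k$. Set
$$n_0=\lceil20/\delta\rceil,\qquad M=\lceil(n_0+20)/\delta\rceil,\qquad N_0=p^{M+1}.$$
The other parameters are chosen in the following order: the frequencies, two widths $\theta_1$ and $\theta$, and the amplitudes. Implicit constants may depend on the parameters already chosen, but never on the stage.

\subsection{Frequencies and resonances}

Let $(r_1,r_2,r_3,r_4)=(1,k/2,-1,1-k/2)$, so that $\sum r_i=1$ and $\sum|r_i|=p$. The system
\begin{equation}\label{eq-d}\sum r_id_i=\sum r_id_i^2=0\end{equation}
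holds at $d=(1,0,1,0)$. Near this point it can be solved for $(d_3,d_4)$, and $d_4/d_2\to k/(k-2)$. After a dilation, we get an open set of pairs $(d_1,d_2)$ for which (\ref{eq-d}) has a solution with all $d_i\geq1$.

Choose such a solution and $\nu_5>1+\max d_i$. Then take $R$ large, $\rho_0,\rho_1\in[R,2R]$ and $\nu_0\in[R^{-3/2},2R^{-3/2}]$. We make these choices so that
$$d_1,\ d_2,\ \nu_0,\ \nu_5,\ \rho_0,\ \rho_1\quad\mbox{are algebraically independent over }\Q.$$
Put $\nu_i=\nu_0+d_i$ for $1\leq i\leq4$. Then $\nu_0=\sum r_i\nu_i$ and $\nu_0^2=\sum r_i\nu_i^2$. Let $\FF$ be the algebraic closure of $\Q(\nu_1,\dots,\nu_5)$ in $\mathbb C$.

Extend $\rho_j$ to a $2$-periodic sequence on $\Z$, and define
$$\lambda_0=1,\quad\lambda_{j+1}=\rho_j\lambda_j,\quad\tau_j=\lambda_j^{\delta-2},\quad\ell_j=\lambda_j^{\delta-1},\quad\eps_j=\lambda_j^{-\delta},\quad\sigma_j=1+t/\tau_j.$$
Thus $\ell_j=\lambda_j\tau_j$ and $\eps_j=(\lambda_j\ell_j)^{-1}$.

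A \emph{beam} is an index $\beta=(j,i)$, where $j\in\Z$ is its stage and $0\leq i\leq5$. It is a signal if $i=0$, a pump if $1\leq i\leq4$, and a booster if $i=5$. Its central frequency is $\nu_\beta=\lambda_j\nu_i$. Let $\Gamma$ be the free abelian group with basis $e_{(j,i)}$, $i\geq1$, and put
\begin{equation}\label{eq-rel}e_{(j,0)}=\sum_{i=1}^4r_ie_{(j,i)}.\end{equation}
These generate all the relations between the $e_\beta$. An element $m\in\Gamma$ is called even or odd according to the parity of the sum of its coordinates, so every $e_\beta$ is odd. It has \emph{length} at most $N$ if it is a sum of at most $N$ vectors $\pm e_\beta$. Its \emph{support} is the set of stages in which it has a nonzero coordinate. We denote by $K^0_m$ and $\Omega^0_m$ the linear extensions of $e_\beta\mapsto\nu_\beta$ and $e_\beta\mapsto\nu_\beta^2$.

\begin{lemma}\label{lem-nonres}
If $m\neq0$, then $K^0_m\neq0$. If in addition $\Omega^0_m=\omega(K^0_m)$, then $m=\pm e_\beta$ for some $\beta$.
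\end{lemma}

\begin{proof}
Assume first that $m=(m_1,\dots,m_5)$ is supported in one stage. The form
$$q(X)=\sum_{i\leq4}r_iX_i^2-\Big(\sum_{i\leq4}r_iX_i\Big)^2$$
depends only on the differences $X_i-X_4$, and its determinant in these variables is $r_1r_2r_3r_4\neq0$. It has rank three, so it is irreducible. It vanishes at $(\nu_1,\dots,\nu_5)$, a point of transcendence degree four. Hence it divides every rational polynomial that vanishes at this point. In particular $K^0_m\neq0$.

If $\Omega^0_m=\omega(K_m^0)$, we get $\sum m_iX_i^2-\vs(\sum m_iX_i)^2=cq$ for some constant $c$. When $c=0$, $m$ has a single nonzero coordinate, equal to $\vs$. When $c\neq0$, the off-diagonal coefficients give $m_5=0$ and $m_i=c'r_i$ with $\vs c'^2=c$. The diagonal ones then give $c'=c$. Thus $m=\vs e_{(j,0)}$.

In general, $K_m^0$ and $\Omega_m^0$ are Laurent polynomials in $\rho_0,\rho_1$ over $\FF$, and $\lambda_j$ is a monomial of degree $j$. So $K^0_m\neq0$. If $j_1>j_2$ are the two largest elements of the support, then $(K_m^0)^2$ has a nonzero term of degree $j_1+j_2$, while $\Omega^0_m$ has none.
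\end{proof}

Let $\M$ be the set of nonzero $m$ that are sums of $k$ vectors $\pm e_\beta$ taken from two consecutive stages. These are the oscillating modes of the leading part of the potential in (\ref{eq-lin}). A \emph{resonant pair} for $(K,\Omega)$, where $K\neq0$, is a solution $(\zeta,\zeta')$ of
\begin{equation}\label{eq-pair}\zeta+\zeta'=K,\qquad\omega(\zeta)+\omega(\zeta')=\Omega.\end{equation}
There is at most one up to order, since $\omega(\zeta)+\omega(K-\zeta)$ is symmetric about $K/2$ and strictly monotone on each side. We also have
\begin{equation}\label{eq-proper}|\omega(\zeta)+\omega(\zeta')|\geq\tfrac12|\zeta+\zeta'|(|\zeta|+|\zeta'|).\end{equation}
The resonant pair for $(K^0_m,\Omega^0_m)$, if it exists, is called the \emph{central pair} of $m$.

\begin{lemma}\label{lem-pairs}
Let $m\in\M$ have a central pair $(\zeta,\zeta')$. Then $\zeta\zeta'\neq0$, and one of the following holds.
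\begin{enumerate}[(a)]
\item $m=\vs e_\beta+\vs'e_{\beta'}$ and $(\zeta,\zeta')=(\vs\nu_\beta,\vs'\nu_{\beta'})$.
\item Neither $|\zeta|$ nor $|\zeta'|$ is the central frequency of a beam.
\end{enumerate}
If the central pairs of two elements of type (b) share an entry up to sign, then these elements have the same support.
\end{lemma}

\begin{proof}
Since $m$ is even, Lemma \ref{lem-nonres} excludes $\zeta\zeta'=0$. If $\zeta=\vs\nu_\beta$, the same lemma applied to $m-\vs e_\beta$ gives (a).

Call monomial a number $c\rho_0^a\rho_1^b$ with $c\in\FF$ and $a,b\in\Z$. If the support of $m$ is $\{j\}$, then $\zeta\in\lambda_j\FF$, so $\zeta$ is a monomial that determines $j$. Suppose now that $m$ is of type (b) with support $\{j,j+1\}$. With $\rho=\rho_j$ and $f=\zeta/\lambda_j$, the system (\ref{eq-pair}) becomes
$$\vs f^2+\vs'(K'+\rho K''-f)^2=\Omega'+\rho^2\Omega'',\qquad\vs=\sgn f,$$
with coefficients in $\FF$ and $K'K''\neq0$. So $f$ is algebraic over $\FF(\rho)$.

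We claim that $f$ is not a monomial. Otherwise $f=c\rho^n$, and the last equation is an identity in $\rho$. If $n\geq2$, the term in $\rho^{n+1}$ cannot cancel. If $n<0$, the term in $\rho^n$ cannot cancel. If $n=0$, we find $c=K'$ and $\omega(K')=\Omega'$. If $n=1$, we find $c=K''$ and $\omega(K'')=\Omega''$. In the last two cases $|\zeta|$ is a central frequency by Lemma \ref{lem-nonres}, which contradicts (b).

It remains to exclude that $\pm\zeta$ also arises from a support $\{j',j'+1\}$ with $j'\neq j$. If $j'-j$ is even, a nonzero power of $\rho_0\rho_1$ would be algebraic over $\FF(\rho_j)$. If $j'-j$ is odd, some number $\zeta\rho_0^a\rho_1^b$ would be algebraic over both $\FF(\rho_0)$ and $\FF(\rho_1)$. It would then belong to $\FF$, contrary to the claim.
\end{proof}

\begin{definition}
A \emph{class} is either a set $\{\nu_\beta\}$, or the set of absolute values of the entries of the central pairs of all elements of type (b) with a given support.
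\end{definition}

The classes are finite and pairwise disjoint. Up to multiplication by powers of $\rho_0\rho_1$, there are finitely many of them. We fix $\theta_1>0$ so small that the intervals $[(1-10\theta_1)\zeta,(1+10\theta_1)\zeta]$, for $\zeta$ in the union of the classes, are pairwise disjoint.

\subsection{Phases and tubes}

To the beam $\beta=(j,i)$ we attach
$$\phi_\beta=\frac{(x-x_\beta)^2}{4(t+\tau_j)},\qquad\xi_\beta=\partial_x\phi_\beta,\qquad y_\beta=\frac{\xi_\beta}{\lambda_j}-\nu_i.$$
Then $\partial_t\phi_\beta+\xi_\beta^2=0$. The level lines of the \emph{label} $y_\beta$ are the rays, which have speed $2\xi_\beta$. The ray $y_\beta=0$ is the \emph{axis}. We often work in the \emph{units of stage $j$}, where time, length and amplitude are measured in $\tau_j$, $\ell_j$ and $\ell_j^{-1/k}$. In these units our construction depends only on the parity of $j$. We refer to this as periodicity.

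For $0\leq i\leq4$ we take $x_\beta=\ell_j(1-4\nu_i)$. In the units of stage $j$, the axes of these five beams are the lines $x=1+2\nu_i(t-1)$ through $O_j=(1,1)$. The axis of $(j+1,0)$ is
$$x=\rho_j^{\delta-1}(1-2\nu_0)+2\nu_0\rho_jt,$$
and it lies in $0<x\lesssim R^{-1/2}$ for $0\leq t\leq1$. It therefore crosses the four pump axes at four distinct points, at times in $(1/2,1)$. Let $Q_j$ be its crossing with the axis of $(j,1)$. We choose $x_{(j,5)}$ so that the axis of the booster passes through $Q_j$.

By (\ref{eq-d}), $\phi_{(j,0)}=\sum r_i\phi_{(j,i)}$ identically. Hence $e_\beta\mapsto\phi_\beta$ extends to a linear map $m\mapsto\phi_m$ on $\Gamma$. We set
$$K_m=\partial_x\phi_m,\qquad\Omega_m=-\partial_t\phi_m,\qquad\Delta_m=\omega(K_m)-\Omega_m.$$

Next we define a closed \emph{tube} $\Sigma_\beta\subset\{t\geq0\}$ of width $O(\theta)$ around each axis. Work in the units of stage $j$, and put $\vartheta=(t-1)/(t+1)$ and $d_0=0$. The labels satisfy $y_i=y_0-d_i\vartheta$ for $i\leq4$. Let $d'<d''$ be the second smallest and the second largest of the distinct numbers $d_0,\dots,d_4$. Consider the triangle
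$$\mathcal G=\{\vartheta\geq-C_1\theta,\quad y_0-d'\vartheta\leq C_2\theta,\quad y_0-d''\vartheta\geq-C_2\theta\}.$$
We choose $C_1$ so that the four strips $\{|y_i|\leq\theta\}$, $1\leq i\leq4$, are disjoint for $\vartheta\leq-C_1\theta$. We then choose $C_2$ so that they enter $\mathcal G$ through its base. The tube of the signal is the union of its forward rays starting from points of $\mathcal G$. The tube of a pump is the analogous union, together with its strip. The tube of the booster is $\{|y_5|\leq C_3\theta\}$, with $C_3$ so large that its interior contains $\Sigma_{(j,1)}\cap\Sigma_{(j+1,0)}$.

A beam is \emph{present} at $(t,x)$ if its tube contains this point. We denote by $\Gamma(t,x)$ the group generated by the $e_\beta$ of the beams present at $(t,x)$.

\begin{lemma}\label{lem-tubes}
If $R$ is large and $\theta$ is small, the following statements hold.
\begin{enumerate}[(i)]
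\item Distinct tubes meet only within $O(\theta)$, in the units of some stage $j$, of one of the following distinct points:
\begin{itemize}
\item $O_j$, for the beams $(j,0),\dots,(j,4)$;
\item $Q_j$, for the beams $(j,1)$, $(j,5)$ and $(j+1,0)$;
\item a simple crossing of $(j+1,0)$ with $(j,0)$, $(j,2)$, $(j,3)$ or $(j,4)$;
\item a simple crossing of $(j,5)$ with $(j,2)$, $(j,3)$ or $(j,4)$.
\end{itemize}
\item If $e_\beta\in\Gamma(t,x)$, then $\beta$ is present at $(t,x)$.
\item If $0\neq\vs e_\beta+\vs'e_{\beta'}\in\Gamma(t,x)$, then $|y_\beta|+|y_{\beta'}|\lesssim\theta$ at $(t,x)$.
\item Let $(t,x)$ lie in a tube of stage $j$, and let $0\neq m\in\Gamma(t,x)$ have length at most $N_0$. Then at this point $K_m$ has the sign of $K_m^0$ and $|K_m|\sim\lambda_j$. Unless $m=\pm e_\beta$, also $|\Delta_m|\sim\lambda_j^2$. If $m\in\M$ and $(K_m,\Omega_m)$ has a resonant pair, then $m$ has a central pair, and their entries agree up to a relative error $\theta_1/2$.
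\end{enumerate}
\end{lemma}

\begin{proof}
(i) In the units of stage $j$, the axes of its pumps and booster start in $-2\nu_5\leq x\leq-1$. Hence all its tubes lie in $\{x\leq Ct-1/2\}$, with $C$ independent of $R$. The pumps and boosters of stages $j'>j$ lie in $\{x\geq Rt-CR^{-1/2}\}$. The signals of stages $j'\geq j+2$ lie in $\{x\geq\nu_0R^2t\}$, and $\nu_0R^2\geq R^{1/2}$. So $(j+1,0)$ is the only beam of a higher stage that can meet stage $j$.

We are left with seven lines of distinct slopes. The booster is faster than $(j,1)$ and meets it at $Q_j$. It thus passes to the right of $O_j$ and never meets the tube of $(j,0)$. The list follows.

(ii) If $\beta$ were absent, we would have a nontrivial relation involving $e_\beta$. By (\ref{eq-rel}), $\beta$ would be one of $(j,0),\dots,(j,4)$, and the other four would be present. This forces $\vartheta\geq-C_1\theta$. In this region, the tubes with $d_i\leq d'$ lie in $\{y_0-d'\vartheta\leq C_2\theta\}$, and those with $d_i\geq d''$ lie in $\{y_0-d''\vartheta\geq-C_2\theta\}$. Among four beams there is one of each kind. So the point is in $\mathcal G$, where all five beams are present.

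(iii) If $\beta=(j,i)$ is absent, then in the same way $i\leq4$ and at least three of $(j,0),\dots,(j,4)$ are present. The point is then within $O(\theta)$ of $O_j$.

(iv) By (i) and periodicity, there are finitely many cases. In each of them, write $m$ as a combination of the beams present. This gives $K_m=K^0_m+O(\theta\lambda_j)$ and $\Omega_m=\Omega_m^0+O(\theta\lambda_j^2)$. The first claims follow from Lemma \ref{lem-nonres}. The last one follows by compactness, thanks to (\ref{eq-proper}).
\end{proof}

We fix a small $c_0>0$ and put $I_j=[(1-c_0)\tau_j,(1+c_0)\tau_j]$. For $\theta$ small, the tubes of $(j,0),\dots,(j,4)$ meet each other only during $I_j$, and they meet no other tube during $I_j$. We also introduce the wider sets
$$\Sigma^*_\beta=\{t\geq0,\ |\xi_\beta-\nu_\beta|<\theta_1\nu_\beta\}.$$
We take $\theta$ so small that $|\xi_\beta-\nu_\beta|<\theta_1\nu_\beta/2$ on $\Sigma_\beta$ and at all points described in (iii).

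\section{Approximate solutions}\label{sec-app}

On a tube of stage $j$ we write $\lambda,\tau,\ell,\eps,\sigma$ for the quantities with index $j$. Where two stages overlap, the two choices are comparable. Set
$$A=\ell^{-1/k}\sigma^{-1/2},\qquad B=A\tau^{-1}\sigma^{-2}.$$
A smooth function $f$ supported in the tubes belongs to $S(\varpi)$ if
$$|(\tau\sigma\partial_t)^a(\ell\sigma\partial_x)^cf|\leq C_{a,c}\,\varpi\quad\mbox{for all }a,c,$$
with constants independent of the stage. For a function $f_\beta$ attached to a beam of stage $j$, we regard $\tilde f_\beta=f_\beta/A$ as a function of $(t,y_\beta)$. Then $\|f_\beta\|=\sqrt2\,\ell_j^{s_k}\|\tilde f_\beta\|_{L^2_y}$.

\subsection{The profile equations}

The leading part of the solution is
$$Z=\sum_\beta\big(a_\beta e^{i\phi_\beta}+\bar a_\beta e^{-i\phi_\beta}\big),\qquad\supp a_\beta\subset\Sigma_\beta.$$
Let $\N_\beta$ be the coefficient of $e^{i\phi_\beta}$ in the expansion of $Z^p$ over $\Gamma$. The profile equations are
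\begin{equation}\label{eq-prof}X_\beta a_\beta+i\mu\xi_\beta\N_\beta=0,\qquad X_\beta=\partial_t+2\xi_\beta\partial_x+\partial_x\xi_\beta.\end{equation}
The last term of $X_\beta$ is multiplication by the function $\partial_x\xi_\beta$, so that $X_\beta a_\beta=A\,\partial_t\tilde a_\beta$.

The relation (\ref{eq-rel}) involves $p+1$ vectors, counted with multiplicity. Therefore
$$\N_\beta=\Pi_\beta a_\beta+\N^{\rm res}_\beta,$$
where $\Pi_\beta$ is a homogeneous polynomial of degree $k/2$ in the $|a_{\beta'}|^2$, with all coefficients positive. The term $\N_\beta^{\rm res}$ vanishes for boosters. For $\beta$ among $(j,0),\dots,(j,4)$, it is a single monomial in these five amplitudes, and it contains each of the four other than $a_\beta$. For the signal,
$$\N^{\rm res}_{(j,0)}=c\,a_{(j,1)}\,a_{(j,2)}^{k/2}\,\bar a_{(j,3)}\,\bar a_{(j,4)}^{k/2-1},\qquad c>0.$$
These monomials and their differentials vanish for $t\notin I_j$. Since $\Pi_\beta$ is real, $|\tilde a_\beta|$ is constant along the rays outside $I_j$. By Lemma \ref{lem-tubes}(ii), the Picard iteration for (\ref{eq-prof}) preserves the support conditions.

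We take zero initial data for the signals, and
$$\tilde a_{(j,i)}(0)=\eta\,\alpha\,e^{i\chi_i}\quad(1\leq i\leq4),\qquad\tilde a_{(j,5)}(0)=g\,\alpha_5,\qquad g^{k-2}\eta^{2p}=G.$$
Here $\alpha\in\C_0^\infty(-\theta,\theta)$ is nonnegative with $\alpha(0)>0$. The real functions $\chi_i$ and $\alpha_5$ will depend only on the parity of $j$. The number $G$ will be large, and then $\eta$ small.

Suppose that the signal of stage $j+1$ satisfies $|\tilde a_{(j+1,0)}|^2=\eta^{2p}J$ after $I_{j+1}$. Here $J$ is a function on the compact interval $Y$ of labels of a signal tube, and we may assume $|Y|\leq1$. This is all we need to solve (\ref{eq-prof}) for stage $j$ until the end of $I_j$. At that time we write
$$|\tilde a_{(j,0)}|^2=\eta^{2p}\,\T_j(J).$$
The equations are polynomial in $J$, so this definition makes sense for real $J\in\C(Y)$ of any sign.

\begin{lemma}\label{lem-switch}
The parameters can be chosen so that there are two closed balls $\mathcal B^\on,\mathcal B^\off\subset\C(Y)$, each mapped into itself by every $\T_j$, with
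\begin{equation}\label{eq-contr}\inf_{\mathcal B^\on}\int J>\sup_{\mathcal B^\off}\int J,\qquad\|\T_j'(J)\|_{L^1\to L^\infty}\leq\frac1{4R}\quad\mbox{on both balls}.\end{equation}
For $J$ in these balls the amplitudes of stage $j$ are smooth during $I_j$, and $\T_j'(J)$ is bounded from $L^1$ to $\C^n$ for every $n$.
\end{lemma}

\begin{proof}
We work in the units of stage $j$, and we first let $\eta\to0$ with $G$ fixed. At the beginning of $I_j$ we have $\tilde a_{(j,i)}=\eta\alpha e^{i\psi_i}$, where $\psi_i-\chi_i$ is the integral of $-\mu\xi_i\Pi_{(j,i)}$ along the ray. The pumps cross the incoming signal transversally, so we may use its label $y'$ as the variable of integration during the crossing. This gives
$$\psi_i(y)=\chi_i(y)+\psi_i^0(y)+\sum_{n=1}^{k/2}\int\kappa_{i,n}(y,y')J(y')^n\,dy',$$
where $\psi_i^0$ and the kernels $\kappa_{i,n}$ are smooth and independent of $J$.

The booster is present only in the crossing with $i=1$, and $g\to\infty$. Hence the only monomial containing $J$ that survives in the limit is $|a_{(j,5)}|^{k-2}|a_{(j+1,0)}|^2$. More precisely, all the kernels tend to zero in $\C^\infty$, except that $\kappa_{1,1}\to G\kappa$, where
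$$\kappa(y,y')=\kappa_0(y,y')\,\alpha_5(y_5(y,y'))^{k-2}.$$
Here $\kappa_0$ is smooth and does not vanish, and $y_5(y,y')$ is the label of the booster at the crossing of the rays $y$ and $y'$. By transversality, $\partial_yy_5\neq0$. Choose $\alpha_5\in\C_0^\infty(-C_3\theta,C_3\theta)$ equal to $e^{Cy_5}$ on the range of $y_5(y,y')$, with $C$ large. Then $\partial_y\kappa$ does not vanish. Let $\mathcal K$ be the operator with kernel $\kappa$.

During $I_j$, write $\tilde a_{(j,i)}=\eta b_i$ for the pumps and $\tilde a_{(j,0)}=\eta^pb_0$. The equations become
$$\partial_tb_i=O(\eta^k),\qquad\partial_tb_0=-i\mu c\,\xi_0\,\sigma^{-k/2}\,b_1b_2^{k/2}\bar b_3\bar b_4^{k/2-1}+O(\eta^k).$$
Each $b_i$ is evaluated at its own label, and the errors are polynomials in $b,\bar b$ with smooth coefficients of size $O(\eta^k)$. The limiting system is explicitly solvable. For $\eta$ small the solution therefore exists on $I_j$, is smooth, and converges together with its derivative with respect to the $\psi_i$. If $\psi_2=\psi_3=\psi_4=0$, the limit of $|b_0|$ at the end of $I_j$ is $|\mathcal E(e^{i\psi_1})|$. Here $\mathcal E$ is an integral operator whose kernel is smooth, compactly supported, nonnegative and not identically zero.

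Set $J_*=(\mathcal E1)^2$, which does not depend on $j$. Choose $\chi_1=-\psi_1^0-G\mathcal KJ_*$, and $\chi_i=-\psi_i^0$ for $i=2,3,4$. Then
$$\T_j(J)\longrightarrow\T^0_j(J)=\big|\mathcal E\big(e^{iG\mathcal K(J-J_*)}\big)\big|^2.$$
The convergence is uniform on bounded subsets of $\C(Y)$, and the derivatives converge in the $L^1\to L^\infty$ norm.

We have $\T_j^0(J_*)=J_*$. Since $\mathcal E$ and $\mathcal K$ are real, we also have $(\T_j^0)'(J_*)=0$. Next let $\|J\|_{L^\infty}\leq1/G$. Then $G\mathcal KJ$ is bounded in $\C^2$, and the derivative of $\mathcal KJ_*$ does not vanish. Two integrations by parts give
$$\big|\mathcal E\big(fe^{iG\mathcal K(J-J_*)}\big)\big|\lesssim G^{-2}\|f\|_{\C^2}.$$
Thus $\T_j^0(J)=O(G^{-4})$ and $(\T^0_j)'(J)=O(G^{-3})$.

We now take $G$ large and let $\mathcal B^\off$ be the ball of radius $1/G$ about $0$. We then let $\mathcal B^\on$ be a small ball about $J_*$, and finally we take $\eta$ small. The smoothness statements follow from the smoothness of the kernels $\kappa_{i,n}$.
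\end{proof}

The contraction $\T_0\circ\T_1$ has a fixed point in each ball. We obtain two $2$-periodic sequences $J_j^\on$ and $J_j^\off$ of smooth nonnegative functions, both satisfying $J_j=\T_j(J_{j+1})$. Each sequence determines the amplitudes of every stage $j$ until the end of $I_j$, and hence all the moduli for all times. The remaining phases are found by integrating $\Pi_\beta$ along the rays. Note that
$$|\xi_\beta\Pi_\beta|\lesssim\tau^{-1}\sigma^{-k/2}\leq\tau^{-1}\sigma^{-2},$$
which is integrable in time, and that the same bound holds for the derivatives in $y$. We have thus found two periodic solutions $a^\on,a^\off\in S(A)$ of (\ref{eq-prof}) with the same initial data. Until Section \ref{sec-end}, $a$ denotes either of them.

\subsection{The linearized profile equations}

Write $p\mu Z^k=\sum_{m\in\M\cup\{0\}}V_me^{i\phi_m}$. The linearization of (\ref{eq-prof}) is
\begin{equation}\label{eq-linprof}X_\beta\gamma_\beta+i\xi_\beta\sum_{\beta'}\big(V_{e_\beta-e_{\beta'}}\gamma_{\beta'}+V_{e_\beta+e_{\beta'}}\bar\gamma_{\beta'}\big)=f_\beta\quad\mbox{in }\Sigma^*_\beta.\end{equation}
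By Lemma \ref{lem-tubes}(iii), this is a closed system for functions $\gamma_\beta$ defined on $\Sigma_\beta^*$.

\begin{lemma}\label{lem-linprof}
\begin{enumerate}[(i)]
\item Let $\gamma_\beta\in L^\infty_tL^2_x$ solve (\ref{eq-linprof}) with $f=0$ on an interval $[t',t'']$, where $t'>0$. Assume that $\|\gamma_\beta(t')\|\leq1$ for all $\beta$. Then $\|\gamma_\beta(t)\|\leq C$, with $C$ independent of $\beta$ and of the times. All norms are taken in $\Sigma^*_\beta$.
\item Let $n\geq1$ and $f_\beta\in S(\eps^nB)$, with $\supp f_\beta\subset\Sigma_\beta$. Then (\ref{eq-linprof}) has a solution $\gamma_\beta\in S(\eps^nA)$ with $\supp\gamma_\beta\subset\Sigma_\beta$ and $\gamma_\beta(0)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), extend $\gamma$ by zero for $t<t'$ and regard the data as a source concentrated at time $t'$. In both cases, let $E_j$ be the sum of $\int\|\tilde f_\beta\|_{L^2_y}dt$ over the beams of stage $j$.

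For a beam of stage $j$ and $t\notin I_j$, the equation is
$$\partial_t\tilde\gamma_\beta=-i\mu\xi_\beta\big(\Pi_\beta\tilde\gamma_\beta+\dot\Pi_\beta\tilde a_\beta\big)+\tilde f_\beta.$$
Here $\dot\Pi_\beta$ is a real linear combination of the quantities $\iota_{\beta'}=2\re(\overline{\tilde a_{\beta'}}\,\tilde\gamma_{\beta'})$. It follows that $\partial_t\iota_\beta=2\re(\overline{\tilde a_\beta}\,\tilde f_\beta)$ outside $I_j$. Let $\dot J_j$ be the value of $\eta^{-2p}\iota_{(j,0)}$ at the end of $I_j$.

Until the end of $I_j$, stage $j$ depends on the other stages only through $\iota_{(j+1,0)}$, which equals $\eta^{2p}\dot J_{j+1}+O(E_{j+1})$. Its response to the first term is the derivative of the nonlinear solution with respect to $J_{j+1}$. By linearity and Gronwall's lemma,
\begin{equation}\label{eq-rec}\dot J_j=\T_j'(J_{j+1})\dot J_{j+1}+O(E_j+E_{j+1})\quad\mbox{in }L^2_y,\end{equation}
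where the last term depends only on the sources. Integrating along the rays after $I_j$ and using the list in Lemma \ref{lem-tubes}(i), we get
\begin{equation}\label{eq-rec2}\sup_t\|\tilde\gamma_{(j,i)}\|_{L^2_y}\lesssim\sum_{|j'-j|\leq1}\big(E_{j'}+\|\dot J_{j'}\|_{L^2_y}\big).\end{equation}

In (i), we have $E_j\lesssim\ell_j^{-s_k}$, and $\dot J_j=0$ for $j$ large. Since $\ell_j/\ell_{j+1}\leq2R$, (\ref{eq-contr}) and (\ref{eq-rec}) give
$$\ell_j^{s_k}\|\dot J_j\|\leq\tfrac12\ell_{j+1}^{s_k}\|\dot J_{j+1}\|+C.$$
Hence $\|\dot J_j\|\lesssim\ell_j^{-s_k}$, and (\ref{eq-rec2}) proves (i).

In (ii), the last term of (\ref{eq-rec}) is $O(\eps_j^n)$ with all its derivatives. Solve (\ref{eq-rec}) by a Neumann series, which converges by (\ref{eq-contr}). Then $\dot J_j=O(\eps_j^n)$, and the same holds for all derivatives because $\T_j'$ is smoothing. Given the $\dot J_j$, solve each stage until the end of $I_j$, and then integrate along the rays. The coefficients and the sources are integrable in time together with their $y$-derivatives, and the time derivatives are read from the equation. This gives $\gamma_\beta\in S(\eps^nA)$. The supports are preserved by Lemma \ref{lem-tubes}(ii).
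\end{proof}

\subsection{Higher order corrections}

For $0\leq t\leq1/4$, the tubes of stages $j<0$ do not meet those of stages $j\geq0$. We restrict ourselves to these times and discard the stages $j<0$.

A real sum $\sum U_me^{i\phi_m}$ is called \emph{admissible} if the $m$ have length at most $N_0$, and if $U_m(t,x)=0$ whenever $m\notin\Gamma(t,x)$. The latter condition is preserved by products. For $m\neq0$ and $\vs=\sgn K_m^0$, we have
\begin{equation}\label{eq-wkb}
\LL(U_me^{i\phi_m})=e^{i\phi_m}\big(i\Delta_m+X_m-i\vs\partial_x^2\big)U_m+2i\vs\partial_x^2P_{-\vs}(U_me^{i\phi_m}),
\end{equation}
where $X_mU=\partial_tU+2|K_m|\partial_xU+(\partial_x|K_m|)U$.

The last term of (\ref{eq-wkb}) is negligible. Indeed, if $\xi$ has sign $-\vs$, then $|K_m-\xi|\gtrsim\lambda+|\xi|$ on the support of $U_m$. Moreover $|\partial_xK_m|\lesssim\eps\lambda^2$, and each $x$-derivative of a symbol costs at most $\ell^{-1}=\eps\lambda$. So each integration by parts in the Fourier transform of $U_me^{i\phi_m}$ gains a factor
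\begin{equation}\label{eq-gain}\frac{\eps\lambda}{\lambda+|\xi|}.\end{equation}
The same applies after multiplication by $x$, because the tubes lie in $|x|\lesssim\ell\sigma\lesssim\lambda$.

\begin{proposition}\label{prop-app}
There is an admissible sum $z$ over odd $m$, such that the coefficients of $z-Z$ belong to $S(\eps A)$, and $F=\LL z+\mu\partial_x(z^p)$ satisfies the following bound. Let $z_j$ and $F_j$ be the contributions to $z$ and $F$ of the $m$ whose support has maximum $j$. Then $F_j$ is smooth, $F_j(t)\in H^\infty$, and
\begin{equation}\label{eq-F}\|\jx\partial_t^a\partial_x^cF_j(t)\|\lesssim\lambda_j^{-1},\qquad a\leq1,\quad c\leq n_0+2,\quad0\leq t\leq1/4.\end{equation}
The functions $z^\on$ and $z^\off$ built from $a^\on$ and $a^\off$ satisfy $z^\on(0)=z^\off(0)$.
\end{proposition}

\begin{proof}
Call formal residual the admissible sum $\sum R_me^{i\phi_m}$ obtained from $F$ by dropping the last term of (\ref{eq-wkb}). We build $z$ by induction on $n$, in such a way that
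\begin{equation}\label{eq-ind}R_m\in S(\eps^{n+1}B)\mbox{ if }m=\pm e_\beta,\qquad R_m\in S(\eps^nB)\mbox{ otherwise}.\end{equation}
We use the relations
$$\lambda A^p\leq B,\qquad(\ell\sigma)^{-2}A=\eps B,\qquad\lambda^{-2}B=\eps\sigma^{-2}A,\qquad(\lambda\ell\sigma)^{-1}\leq\eps.$$
Together with (\ref{eq-prof}), they show that $z=Z$ satisfies (\ref{eq-ind}) with $n=0$.

Assume (\ref{eq-ind}). For $m\neq\pm e_\beta$, add $iR_m/\Delta_m$ to the coefficient of $e^{i\phi_m}$. By Lemma \ref{lem-tubes}(iv), this correction is in $S(\eps^{n+1}\sigma^{-2}A)$. All coefficients of the new residual are then in $S(\eps^{n+1}B)$.

The new coefficient $R_{e_\beta}$ is supported in $\Sigma_\beta$, by Lemma \ref{lem-tubes}(ii). Let $\gamma$ be given by Lemma \ref{lem-linprof}(ii) with $f_\beta=-R_{e_\beta}$, and add $2\re\sum\gamma_\beta e^{i\phi_\beta}$ to $z$. What remains in the modes $\pm e_\beta$ contains an extra derivative of an amplitude, a factor of $z-Z$, or two factors of $\gamma$. This gives (\ref{eq-ind}) with $n+1$.

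We stop at $n=M$. Each step multiplies lengths by at most $p$, so they never exceed $N_0$. Since $\eps^M\leq\lambda^{-n_0-20}$, the formal residual satisfies (\ref{eq-F}). By (\ref{eq-gain}), so do the terms that were dropped.

Finally, for $t\leq\tau_j/4$ the tubes of stage $j$ meet no signal and no tube of another stage. On this part of the tubes we have $a^\on=a^\off$. Each correction is obtained there by local operations or by transport from zero data. The two constructions therefore agree on this set, and in particular at $t=0$.
\end{proof}

For later use we record that
\begin{equation}\label{eq-z}|\partial_t^a\partial_x^cz|\lesssim\lambda^{2a+c}A\quad\mbox{on the tubes},\qquad\|z_j(t)\|_{H^s}\lesssim\lambda_j^s\ell_j^{s_k}.\end{equation}
The last bound is summable in $j$ by our choice of $\delta$. Hence $z\in\C([0,1/4],H^s)$.

\section{Linear estimates}\label{sec-lin}

Let $V=p\mu z^k$ and $c_j(t)=\tau_j^{-1}\sigma_j^{-2}$. Then
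$$\int_0^\infty c_j\,dt=1,\qquad\sum_jc_j(t)\lesssim\frac1t.$$
On the tubes of stage $j$ we have $|\partial_xV|\lesssim c_j$ and $\lambda_j|V_m|\lesssim c_j$. The aim of this section is the following estimate.

\begin{proposition}\label{prop-lin}
There exist $T_1,\kappa_1>0$ with the following property. Let $0<t'<t\leq T_1$, and let $W$ be a real function on $[t',t]\times\R$ such that
$$\|W(t'')\|_{L^\infty}+t''\|\partial_xW(t'')\|_{L^\infty}\leq\kappa_1\quad\mbox{for }t'\leq t''\leq t.$$
Then every real $L^2$ solution of $\LL w+\partial_x((V+W)w)=f$ satisfies
$$\|w(t)\|\lesssim\Big(\frac t{t'}\Big)^{1/10}\|w(t')\|+\int_{t'}^t\Big(\frac t{t''}\Big)^{1/10}\|f(t'')\|\,dt''.$$
\end{proposition}

We argue by compactness. Fix $\Theta>1$, pass to the units of an even stage $j$, and let $j\to\infty$. Put $h=\eps_j$. By periodicity, the amplitudes $a_\beta$ are unchanged after relabelling, while the phases become $\phi_\beta/h$. We are led to a sequence of real solutions $w=w^h$ of
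\begin{equation}\label{eq-h}
\partial_tw+h\H\partial_x^2w+h\partial_x(U^hw)=0\quad\mbox{on }[1,\Theta],\qquad\|w(1)\|\leq1,
\end{equation}
where
\begin{equation}\label{eq-U}U^h=\sum_{m\in\M\cup\{0\}}V_me^{i\phi_m/h}+W^h,\qquad\|W^h\|_{L^\infty}+\|h\partial_xW^h\|_{L^\infty}\to0.\end{equation}
In the sum, the stages below $-j$ are omitted.

If the support of $m$ has maximum $l$, then $|h\partial_x(V_me^{i\phi_m/h})|\lesssim c_l$. Also $\|h\partial_xV_0\|_{L^\infty}\to0$, because $|h\partial_xV_0|\lesssim h\eps_lc_l$ on stage $l$, and $h\eps_l\leq1$ for $l\geq-j$. In particular $U^h$ and $h\partial_xU^h$ are bounded, so $w^h$ is bounded in $L^\infty_tL^2_x$ by a constant depending on $\Theta$. After extraction, $e^{-i\phi_\beta/h}w^h$ converges weakly to some $\gamma_\beta$ for every $\beta$. We may assume that its value at $t=1$ converges weakly as well.

\subsection{Bilinear limits}

In the next lemma, $b$ is the product of a smooth compactly supported function and the indicator function of a time interval in $[1,\Theta]$. For bounded symbols $\chi_1,\chi_2$, set
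$$\mathcal Q_m(\chi_1,\chi_2)=\iint b\,e^{i\phi_m/h}\,\overline{\chi_1(hD)w}\ \overline{\chi_2(hD)w}\,dx\,dt.$$
Part (iii) is a compensated compactness statement in the spirit of \cite{JMR}.

\begin{lemma}\label{lem-bil}
\begin{enumerate}[(i)]
\item If $m\in\Gamma$ and $\Delta_m\neq0$ on $\supp b$, then $\iint be^{-i\phi_m/h}w\to0$.
\item Let $m\in\M$ and $\supp b\subset\supp V_m$. Assume that at every point of $\supp b$, $(K_m,\Omega_m)$ has no resonant pair in $\supp\chi_1\times\supp\chi_2$. Then $\mathcal Q_m(\chi_1,\chi_2)\to0$.
\item Let $m=\vs e_\beta+\vs'e_{\beta'}$ with $\beta\neq\beta'$, and let $\supp b\subset\supp V_m$. Let $\chi_1,\chi_2$ be smooth and supported within a relative distance $3\theta_1$ of $\vs\nu_\beta$ and $\vs'\nu_{\beta'}$ respectively. Then
$$\limsup|\mathcal Q_m(\chi_1,\chi_2)|\leq\|\chi_1\|_{L^\infty}\|\chi_2\|_{L^\infty}\iint|b|\,|\gamma_\beta|\,|\gamma_{\beta'}|.$$
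\end{enumerate}
\end{lemma}

\begin{proof}
Since $w$ is bounded in $L^\infty_tL^2_x$, we may assume that $b$ is smooth and supported in $1<t<\Theta$. Multiply $w$ by a cutoff in time equal to one on $\supp b$, and decompose the product into waves $e^{i(\zeta x-\varpi t)/h}$. By (\ref{eq-h}), the multiplier $(\varpi-\omega(\zeta))/\langle\zeta\rangle$ applied to this product gives $O(h)$ in $L^2_{t,x}$. Up to an error $O(h^{1/2})$ in $L^2_{t,x}$, its spectrum thus lies in
\begin{equation}\label{eq-mod}|\varpi-\omega(\zeta)|\leq h^{1/2}\langle\zeta\rangle.\end{equation}
By non-stationary phase, the spectrum of $be^{i\phi_m/h}$ lies in any fixed neighborhood of the compact set $(K_m,\Omega_m)(\supp b)$, up to an error $O(h^\infty)$ in $L^2\cap L^\infty$. This proves (i).

For (ii), consider two points satisfying (\ref{eq-mod}) whose sum lies in this neighborhood. They remain bounded, by (\ref{eq-proper}) and because $K_m\neq0$. As $h\to0$ and the neighborhood shrinks, they approach a resonant pair. The hypothesis excludes this, and (ii) follows.

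We turn to (iii). Take a partition $\sum\varphi^2=1$ on $\supp b$, subordinate to discs of small radius $\varrho$. For a disc with center $X$, put
$$q=\varphi e^{-i\vs\phi_\beta/h}\chi_1(hD)w,\qquad q'=\varphi e^{-i\vs'\phi_{\beta'}/h}\chi_2(hD)w.$$
Then $\sum\|q\|_{L^2_{t,x}}\|q'\|_{L^2_{t,x}}\lesssim1$, and $\mathcal Q_m=\sum b(X)\iint\overline{qq'}+O(\varrho)$. The weak limit of $q$ has modulus $|\varphi\chi_1(\vs\xi_\beta)\gamma_\beta|$, and similarly for $q'$.

The operator $\chi_1(hD)h\partial_x$ is bounded on $L^2$. So (\ref{eq-h}) and the eikonal equation give
$$\big(\partial_t+2\xi_\beta(X)\partial_x-i\vs h\partial_x^2\big)q=f_1+\partial_xf_2,$$
with $\|f_1\|_{L^2_{t,x}}\leq C_\varrho$ and $\|f_2\|_{L^2_{t,x}}\lesssim\varrho\|q\|_{L^2_{t,x}}$. Let $(\xi_0,\xi_1)$ denote here the usual variables dual to $(t,x)$. By Lemma \ref{lem-tubes}(iii), the spectrum of $q$ lies in $|h\xi_1|\leq4\theta_1\nu_\beta$, up to $o(1)$ in $L^2$. On this set, and outside the cone
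$$|\xi_0+2\nu_\beta\xi_1|\leq12\theta_1\nu_\beta|\xi_1|,$$
the symbol of the operator above has size at least $c|(\xi_0,\xi_1)|$. Hence the part of $\hat q$ outside this cone and outside a ball of radius $L$ has norm at most $C_\varrho/L+C\varrho\|q\|_{L^2_{t,x}}+o(1)$.

The same holds for $q'$. The two cones are symmetric about the origin, and they meet only there, by the choice of $\theta_1$. Inside the ball, $\hat q$ and $\hat q'$ converge strongly, because $q$ and $q'$ have fixed compact support. We obtain (iii) from Plancherel's formula by letting $h\to0$, then $L\to\infty$, and then $\varrho\to0$.
\end{proof}

\subsection{Linear estimates for equation (\ref{eq-lin})}

\begin{lemma}\label{lem-log}
There is a constant $C$, independent of $\Theta$, such that every sequence satisfying (\ref{eq-h}) and (\ref{eq-U}) obeys
$$\limsup_{h\to0}\|w^h(\Theta)\|^2\leq1+C\log\Theta.$$
\end{lemma}

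\begin{proof}
We may pass to a subsequence that realizes the upper limit, and then extract as above.

\emph{Step 1: the weak limits.} Test (\ref{eq-h}) against $\varphi e^{-i\phi_\beta/h}$, where $\varphi$ is smooth and compactly supported in $\Sigma_\beta^*\cap\{t<\Theta\}$. We find in $\Sigma^*_\beta$ that
$$X_\beta\gamma_\beta+i\xi_\beta\sum_m\lim V_m\,e^{-i\phi_{e_\beta-m}/h}w=0,$$
where the limits are weak and the sum is locally finite. The data at $t=1$ have norm at most one.

Let $m\in\M$, and suppose that $\Delta_{e_\beta-m}$ vanishes at some point of $\Sigma_\beta^*\cap\supp V_m$. Then $(\xi_\beta,K_m-\xi_\beta)$ is a resonant pair at that point. By Lemma \ref{lem-tubes}(iv) and the choice of $\theta_1$, $\nu_\beta$ is an entry of the central pair of $m$. Lemma \ref{lem-pairs} then gives $e_\beta-m=\pm e_{\beta'}$. All other $m\in\M$ contribute zero, by Lemma \ref{lem-bil}(i). So $\gamma$ solves (\ref{eq-linprof}) with $f=0$, and Lemma \ref{lem-linprof}(i) yields
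\begin{equation}\label{eq-gamma}\|\gamma_\beta(t)\|_{L^2(\Sigma^*_\beta)}\leq C.\end{equation}

\emph{Step 2: the energy of a class.} Let $\mathcal R$ be a class attached to a beam of stage $l$, or to a support with maximum $l$. Its elements are of size $\lambda_l$. Choose a smooth even function $0\leq\chi\leq1$, equal to one within a relative distance $\theta_1$ of $\pm\mathcal R$, and supported within a relative distance $2\theta_1$. Put
$$E_{\mathcal R}(t)=\limsup_{h\to0}\|\chi(hD)w(t)\|^2.$$
We have
$$\frac d{dt}\|\chi(hD)w\|^2=2\int\big(h\partial_x\chi^2(hD)w\big)\,U^hw.$$
The operator $h\partial_x\chi^2(hD)$ is antisymmetric, with a Schwartz kernel at scale $h$. Writing the integral as a commutator, we see that any part $U$ of the potential contributes at most $C_\chi\|h\partial_xU\|_{L^\infty}\|w\|^2$. Hence $W^h$ and $V_0$ contribute nothing in the limit. By dominated convergence, the $m\in\M$ can be treated one at a time.

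After integration in time, the term with index $m$ is $2\mathcal Q_m(i\zeta\chi^2,1)$, with $b$ equal to $V_m$ on $[1,t]$. By Lemma \ref{lem-bil}(ii) and Lemma \ref{lem-tubes}(iv), it tends to zero unless $m$ has a central pair with an entry in $\pm\mathcal R$. By Lemma \ref{lem-pairs}, there is a bounded number of such $m$, and they involve only the stages $l-1,l,l+1$. They fall into two cases.
\begin{itemize}
\item Both entries are in $\pm\mathcal R$. Lemma \ref{lem-bil}(ii) allows us to replace the second symbol by $\chi$. The upper limit is then at most $C\int_1^tc_lE_{\mathcal R}$.
\item $\mathcal R=\{\nu_\beta\}$ and $m=\vs e_\beta+\vs'e_{\beta'}$ with $\beta'\neq\beta$. Lemma \ref{lem-bil}(ii) allows us to localize the two symbols near $\vs\nu_\beta$ and $\vs'\nu_{\beta'}$. By Lemma \ref{lem-bil}(iii) and (\ref{eq-gamma}), the upper limit is at most $C\int_1^tc_l$.
\end{itemize}
Therefore $E_{\mathcal R}(t)\leq1+C\int_1^tc_l(1+E_{\mathcal R})$. Since $\int c_l\leq1$, Gronwall's lemma gives $E_{\mathcal R}(t)\leq C$, uniformly in $\mathcal R$ and $\Theta$.

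\emph{Step 3: the total energy.} We have $\frac d{dt}\|w\|^2=-\int h\partial_xU^h\,w^2$. As in Step 2, only the terms $iK_mV_me^{i\phi_m/h}$ with $m\in\M$ matter. By Lemma \ref{lem-bil}(ii), we may localize the two factors $w$ to the classes containing the central pair of $m$. If there is no central pair, the term tends to zero. Step 2 now gives
$$\limsup_{h\to0}\|w(\Theta)\|^2\leq1+C\sum_l\int_1^\Theta c_l\,dt\leq1+C\log\Theta.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-lin}]
Choose $\Theta=\tau_{-2n}$ with $n$ so large that $1+C\log\Theta<\Theta^{1/5}$. We claim that if $j$ is even and large and $\kappa_1$ is small, then the propagator from time $\tau_j$ to time $\Theta\tau_j=\tau_{j-2n}$ has norm at most $\Theta^{1/10}$.

Otherwise there are counterexamples with $j\to\infty$ and $\kappa_1\to0$. After rescaling they satisfy (\ref{eq-h}) and (\ref{eq-U}), where $W^h$ comes from $W+V-p\mu Z^k$. Indeed, the coefficients of $V-p\mu Z^k$ carry an extra factor $h\eps_l$ on stage $l$. This contradicts Lemma \ref{lem-log}.

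Now iterate the claim. On the two leftover intervals use the energy estimate, with $\|\partial_x(V+W)\|_{L^\infty}\lesssim1/t$. This proves the proposition when $f=0$, and the general case follows from Duhamel's formula.
\end{proof}

\section{Non-uniqueness for $s<s_k$}\label{sec-proof}

We write $t^{a-}$ for $t^{a-C\delta}$, where $C$ depends only on $k$. Our choice of $\delta$ ensures that $C\delta<1/100$ in each of the finitely many uses of this notation.

For $n$ large, set
$$t_n=\tau_n^{1/2},\qquad z^n=\sum_{j\leq n}z_j,\qquad F^n=\sum_{j\leq n}F_j,\qquad V^n=p\mu(z^n)^k.$$
For $t\geq t_n$, the tubes of stages $j\leq n$ are disjoint from the others. At these times we thus have $\LL z^n+\mu\partial_x((z^n)^p)=F^n$, and
\begin{equation}\label{eq-trunc}\|V-V^n\|_{L^\infty}+t\|\partial_x(V-V^n)\|_{L^\infty}\lesssim\lambda_n^{-1}+\tau_n^{1/2}\longrightarrow0.\end{equation}
All the estimates below hold for $t_n\leq t\leq1/4$, uniformly in $n$.

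\subsection{Nonlinear estimates}

The error $F^n$ does not vanish at $t=0$. We first remove its leading part.

\begin{lemma}\label{lem-b}
There is a smooth real function $b$, with $b(t)\in H^\infty$, such that
$$\|\jx b\|\lesssim t,\qquad\|\partial_x^2b\|+\|\partial_tb\|\lesssim1,\qquad\|\partial_x\partial_tb\|\lesssim t^{-1/2},$$
and such that $E=F^n+\LL b+\partial_x(V^nb)$ satisfies
$$\|\jx E\|+t\|\partial_tE\|\lesssim t^{1/4-}.$$
\end{lemma}

\begin{proof}
Let $\psi=-F^n(0)$. By (\ref{eq-F}), $\jx\partial_x^c\psi$ is bounded in $L^2\cap L^\infty$ for $c\leq n_0+1$. Moreover
$$F^n+\LL(t\psi)=F^n(t)-F^n(0)+t\H\psi''$$
satisfies the bound required of $E$.

Write $V^n=\sum\mathcal V_me^{i\phi_m}$. This is an admissible sum over even $m$, with $\mathcal V_m\in S(\ell^{-1}\sigma^{-2})$. Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. With $j(m)$ the maximum of the support of $m$, we put
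$$b=t\psi+b',\qquad b'=-t\psi\sum_{m\neq0}\chi(t/\tau_{j(m)})\,\frac{K_m}{\Delta_m}\,\mathcal V_m\,e^{i\phi_m}.$$
The amplitudes in $b'$ are $O(\lambda^{-2}\sigma^{-1}\jx^{-1})$, on sets of length $O(\ell\sigma)$. So for $2a+c\leq3$,
$$\|\jx\partial_t^a\partial_x^cb'\|\lesssim\sum_{\tau_j\leq t}\lambda_j^{2a+c-2}\ell_j^{1/2}\sigma_j^{-1/2}.$$
This gives the bounds on $b$.

It remains to estimate $\LL b'+\partial_x(V^nb)$. The nonlocal terms of (\ref{eq-wkb}) are handled by $n_0$ uses of (\ref{eq-gain}). They contribute $O(\lambda_j^{-2})$ for each $j$ with $\tau_j\leq t$, hence $O(t)$ in total. We estimate the other terms stage by stage. Note that the operator $t\partial_t$ costs at most $C\sigma_j/\eps_j$.

If $t\leq2\tau_j$, all the amplitudes are $O(t\tau_j^{-1}\jx^{-1})$. The contribution of the stage is then $O(\eps_j^{-1}t\tau_j^{-1}\ell_j^{1/2})$.

If $t\geq2\tau_j$, the main terms $iK_m\mathcal V_mt\psi$ have size $\sigma_j^{-1}\jx^{-1}$, and they cancel against $\LL b'$. Every remaining term gains a factor $\eps_j/\sigma_j+\lambda_j^{-1}$, from a derivative of an amplitude, a derivative of $\psi$, or an extra factor $V^n/\lambda_j$. The contribution of the stage is at most a constant times
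$$\frac{\sigma_j}{\eps_j}\cdot\frac1{\sigma_j}\Big(\frac{\eps_j}{\sigma_j}+\frac1{\lambda_j}\Big)(\ell_j\sigma_j)^{1/2}=\big(\sigma_j^{-1/2}+\ell_j\sigma_j^{1/2}\big)\ell_j^{1/2}\lesssim\eps_j^{-1/2}\ell_j^{1/2}.$$
Both series are geometric and are dominated by their terms with $\tau_j\sim t$. Their sum is $O(t^{1/4-})$.
\end{proof}

Now set
$$N(z,v)=\mu\big((z+v)^p-z^p-pz^kv\big)=\mu\sum_{q=2}^p\binom pqz^{p-q}v^q.$$

\begin{lemma}\label{lem-nl}
Assume that $\|\jx v\|\lesssim t$ and $\|\partial_x^2v\|\lesssim1$. Evaluate $N$ and its partial derivatives $N_z,N_v$ at $(z^n,v)$. Then
$$\|\jx\partial_xN\|\lesssim t^{5/8-},\qquad\|\partial_x(N_z\,\partial_tz^n)\|\lesssim t^{-5/8-},$$
$$\|N_v\|_{L^\infty}\lesssim t^{1/4},\qquad\|\partial_xN_v\|_{L^\infty}\lesssim t^{-3/8-}.$$
\end{lemma}

\begin{proof}
We write $z$ for $z^n$. By interpolation,
\begin{equation}\label{eq-v}\|\partial_xv\|\lesssim t^{1/2},\qquad\|\jx^{1/2}v\|_{L^\infty}\lesssim t^{3/4},\qquad\|\partial_xv\|_{L^\infty}\lesssim t^{1/4}.\end{equation}
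Consequently,
$$\|\jx^{\frac{q+1}2}v^q\|\lesssim t^{1+\frac34(q-1)},\qquad\|\jx^{\frac{q-1}2}v^{q-1}\partial_xv\|\lesssim t^{\frac12+\frac34(q-1)}.$$
On the tubes we have $|x|\lesssim\ell\sigma$ and $\tau^{1/2}\leq\ell\leq1$. So (\ref{eq-z}) gives
\begin{equation}\label{eq-zinf}|z|\lesssim|x|^{-1/k},\qquad\|\jx^{1/2}z\|_{L^\infty}\lesssim t^{-1/(2k)}.\end{equation}

High frequencies are located far from the origin. Indeed, either $\sigma$ is bounded, or $x\gtrsim\lambda t$. In both cases $\lambda\lesssim\jx/t$. Also $A\lesssim\lambda^\delta t^{-1/(2k)}\langle\lambda t^{1/2}\rangle^{-3/4}$, since $k\geq4$. Hence, for $1\leq d\leq k$,
\begin{equation}\label{eq-zd}|\partial_t^a\partial_x^c(z^d)|\lesssim\Big(\frac\jx t\Big)^{k\delta}\,t^{-a-\frac c2-\frac12}\,\Big(\frac\jx{t^{1/2}}\Big)^{(2a+c-\frac34d)_+}.\end{equation}
In particular $|\partial_x(z^d)|\lesssim t^{-9/8-}\jx^{1/2}$. Together with (\ref{eq-v}) and (\ref{eq-zinf}), this gives the bounds on $\partial_xN$, $N_v$ and $\partial_xN_v$.

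The expression $\partial_x(N_z\partial_tz)$ is a combination of the terms $\partial_x\partial_t(z^d)v^q$ and $\partial_t(z^d)v^{q-1}\partial_xv$, with $d=p-q\geq1$ and $q\geq2$. For the first term, the last exponent in (\ref{eq-zd}) is
$$e=(3-\tfrac34d)_+\leq\tfrac34\min(q-1,3)<\tfrac12(q+1).$$
Its norm is therefore at most $Ct^{-2-\frac e2+1+\frac34(q-1)-}\leq Ct^{-5/8-}$. For the second term, the exponent is $e'=(e-1)_+<\frac12(q-1)$. Its norm is at most $Ct^{-\frac32-\frac{e'}2+\frac12+\frac34(q-1)-}\leq Ct^{-1/2-}$.
\end{proof}

\subsection{Existence of the two solutions}

Let $u^n$ be the maximal $H^\infty$ solution of (\ref{gBO}) with $u^n(t_n)=z^n(t_n)+b(t_n)$. Write $u^n=z^n+v$ and $v=b+w$. Then $w(t_n)=0$, and
\begin{equation}\label{eq-w}\LL w+\partial_x(V^nw)=-E-\partial_xN.\end{equation}

\begin{proposition}\label{prop-boot}
There is $T_2>0$ such that, for all large $n$, the solution $u^n$ exists on $[t_n,T_2]$ and satisfies
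\begin{equation}\label{eq-boot}\|\jx w(t)\|\leq t^{6/5},\qquad\|\partial_x^2w(t)\|\leq t^{1/6},\end{equation}
as well as $\|\partial_tw(t)\|\lesssim1$.
\end{proposition}

\begin{proof}
Assume that (\ref{eq-boot}) holds on an interval $[t_n,t_*]$ with $t_*\leq T_2$. Then $\|\partial_xw\|\leq t^{41/60}$, and Lemma \ref{lem-nl} applies to $v$. By (\ref{eq-trunc}), Proposition \ref{prop-lin} applies to the potential $V^n$. If $T_2$ is small, it also applies to $V^n+N_v$.

The right-hand side of (\ref{eq-w}) is $O(t^{1/4-})$ in $L^2$, so $\|w\|\lesssim t^{5/4-}$. Next,
$$\LL(xw)+\partial_x(V^nxw)=2|D|w+V^nw-x(E+\partial_xN).$$
Since $\|V^n\|_{L^\infty}\lesssim t^{-1/2}$, the right-hand side is again $O(t^{1/4-})$. Thus
$$\|\jx w\|\lesssim t^{5/4-}.$$

To control two space derivatives, we differentiate (\ref{eq-w}) in time:
$$\LL\partial_tw+\partial_x\big((V^n+N_v)\partial_tw\big)=-\partial_tE-\partial_x\big(\partial_tV^n\,w+N_v\,\partial_tb+N_z\,\partial_tz^n\big).$$
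We have $|\partial_tV^n|\lesssim\lambda^2\ell^{-1}\sigma^{-2}\lesssim t^{-3/2-}$. By (\ref{eq-zd}) with $d=k$, we also have $|\partial_x\partial_tV^n|\lesssim t^{-2-}\jx$. Hence
$$\|\partial_x(\partial_tV^n\,w)\|\lesssim t^{-4/5-}+t^{-49/60-}.$$
The other terms on the right are $O(t^{-3/4-})$, by Lemmas \ref{lem-b} and \ref{lem-nl}. At the initial time, (\ref{eq-w}) gives $\|\partial_tw(t_n)\|\lesssim t_n^{1/4-}$. Proposition \ref{prop-lin} now yields $\|\partial_tw\|\lesssim t^{11/60-}$. Returning to (\ref{eq-w}), we find
$$\|\partial_x^2w\|\leq\|\partial_tw\|+\|\partial_x(V^nw)\|+\|E\|+\|\partial_xN\|\lesssim t^{11/60-}.$$
For $T_2$ small, independently of $n$, these bounds improve (\ref{eq-boot}) by a factor of two. We conclude by continuity and the $H^2$ continuation criterion.
\end{proof}

\subsection{Proof of Theorems \ref{th-main} and \ref{th-sharp}}\label{sec-end}

Extend $v^n=u^n-z^n$ to $[0,t_n]$ by its value at $t_n$. This sequence is bounded in $H^2\cap L^2(\jx^2dx)$, and it is uniformly Lipschitz in time with values in $L^2$. By Ascoli's theorem, a subsequence converges in $\C([0,T_2],H^1)$ to a function $v$. The limit satisfies
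$$\|\jx v(t)\|\lesssim t,\qquad\|\partial_x^2v(t)\|\lesssim1.$$
Put $u=z+v$ and $T=T_2/2$. By (\ref{eq-z}), $z^n\to z$ in $\C([0,T_2],H^s)$. Hence, along the subsequence, the smooth solutions $u^n(\cdot+t_n)$ converge to $u$ in $\C([0,T],H^s)$. This is property (i). For $t>0$ only finitely many tubes meet a given compact set, so $z(t)$ is smooth. Property (ii) then follows from (\ref{eq-v}) and (\ref{eq-zinf}). These pointwise bounds are uniform in $n$, so we can pass to the limit in the equation. Thus $u$ solves (\ref{gBO}), and $u(0)=z(0)$.

Applying this to $a^\on$ and $a^\off$, we obtain two solutions $u^\on$ and $u^\off$. By Proposition \ref{prop-app} they have the same initial value $u_0$. At $t=0$ the tubes of stage $j$ lie in $-C\ell_j\leq x\leq-\ell_j/2$. So $u_0$ is compactly supported and smooth away from the origin.

We now show that the solutions differ. By Lemma \ref{lem-tubes}(i), there is $C_*$ such that the signal tube $\Sigma_{(j,0)}$ meets no other tube for $t\geq C_*\tau_j$. Given a small $t>0$, choose $j$ with $C_*\tau_j\leq t<C_*\tau_{j-1}$. On the section $\Sigma$ of this tube at time $t$, each of the two approximate solutions satisfies
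$$\int_\Sigma z(t,x)^2\,dx=\ell_j^{2s_k}\Big(4\eta^{2p}\int J_j\,dy+O(\eps_j)\Big).$$
By (\ref{eq-contr}), for $t$ small,
$$\|u^\on(t)-u^\off(t)\|\geq c\,\ell_j^{s_k}-Ct\geq c'\,t^{1/4}-Ct>0.$$
We reduce $T$ accordingly. Finally, the scaling $u\mapsto\lambda^{1/k}u(\lambda^2t,\lambda x)$ preserves all the properties obtained so far. Since $s<s_k$, it makes $\|u_0\|_{H^s}$ arbitrarily small as $\lambda\to\infty$. This proves Theorem \ref{th-main}.

In Theorem \ref{th-sharp}, the case $s\geq s_k$ is the result of \cite{Ve}. If $s<s_k$, apply Theorem \ref{th-main} with the exponent $\max(s,0)$. It provides two sequences of smooth solutions whose data both converge to $u_0$ in $H^s$, and whose values at each time $t\in(0,T]$ have different limits. Theorem \ref{th-sharp} follows. \hfill$\square$

\end{document}
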